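\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\calS}{{\mathcal{S}}}
\newcommand{\calU}{{\mathcal{U}}}
\newcommand{\calO}{{\mathcal{O}}}
\newcommand{\calI}{{\mathcal{I}}}
\newcommand{\bx}{{\mathbf{x}}}
\newcommand{\bp}{{\mathbf{p}}}
\newcommand{\bq}{{\mathbf{q}}}
\newcommand{\bP}{{\mathbf{P}}}
\newcommand{\WF}{{\mathrm{WF}}}
\newcommand{\supp}{{\mathrm{supp\,}}}
\newcommand{\Vp}{{\overline{V}_+}}
\newcommand{\rin}{{\mathrm{in}}}
\newcommand{\rout}{{\mathrm{out}}}
\newcommand{\tr}{{\mathrm{tr}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Singularities of the four-point distribution of the
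$\Phi^4_3$ field (with a counterexample to the causal microlocal
spectrum condition)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every Wightman field satisfies the microlocal spectrum condition of
Brunetti, Fredenhagen and K\"ohler. Free fields and their Wick
polynomials satisfy a stronger version, in which singularities are
carried by causal curves joining the arguments. We show that the
stronger version does not follow from the Wightman axioms. The exact
four-point distribution of the $\Phi^4_3$ field is singular, and not
even of class $C^1$, wherever its arguments are joined to a common
vertex by two incoming and two outgoing light rays which have distinct
directions and conserve momentum. These position space Landau
singularities were known in perturbation theory; here they are obtained
at fixed coupling. The example is minimal: the causal version always
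holds in two dimensions, and for at most three points in any dimension.
\end{abstract}

\section{Introduction}

A curved spacetime has no translations, and positivity of the energy
must be expressed there as a condition on wave front sets. One would
like to know how strong this condition can be if it is to hold for
interacting fields. The question already arises in Minkowski space,
where it can be tested on the models of constructive field theory.

Radzikowski~\cite{Rad} characterized the Hadamard states of a free field
by the wave front set of their two-point distribution. Brunetti,
Fredenhagen and K\"ohler~\cite[Def.~4.1]{BFK} then formulated a
\emph{microlocal spectrum condition} for all the $n$-point distributions
$W_n$ of a general field. It allows a covector
$(x_1,\dots,x_n;k_1,\dots,k_n)$ if the points $x_i$ can be joined by
curves carrying future directed momenta, so that $k_i$ is the net
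momentum leaving $x_i$. If the curves are arbitrary, the condition is a
consequence of the Wightman axioms~\cite[Thm~4.6]{BFK}.

Arbitrary curves, however, let momentum pass between spacelike separated
points. The same authors therefore introduced two stronger versions,
with causal and with lightlike curves. They described a five-point
covector excluded by the causal version and asked whether such a
covector can be singular in some state (see~\cite[Sect.~4]{Sanders}).
Verch~\cite[Sect.~3.3]{Verch} likewise left open whether the curves
should be restricted. The known results were in favor of the stronger
versions: they hold for Wick polynomials of the free field~\cite{BFK},
and Sanders proved that a generalized free field satisfies them as soon
as its two-point distribution does~\cite[Cor.~4.3]{Sanders}.

Perturbation theory points the other way. The wave front set bound of
Hollands~\cite{Hollands} for interacting fields contains graphs with
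internal vertices although, as he notes, an upper bound does not show
that these vertices contribute. Maldacena, Simmons-Duffin and
Zhiboedov~\cite[Sect.~2]{MSZ} derived position space Landau rules and
exhibited such a singularity at first order in $\phi^4$ theory. They
also argued that certain singularities of perturbative holographic
correlators are absent from the exact answer, and for conformal theories
in more than two dimensions the relation between exact singularities and
Landau diagrams is a conjecture~\cite{Snowmass}. In the weakly coupled
$\Phi^4_3$ model, perturbation theory is asymptotic~\cite{FO,MS} and
scattering is non-trivial~\cite{Const}. But these results concern a
fixed test function and a coupling which tends to zero, whereas the wave
front set concerns a fixed coupling and a frequency which tends to
infinity.

In this paper we prove that the Landau singularities with one vertex
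are present in the exact $\Phi^4_3$ theory. Let $p_1,\dots,p_4$ be
future directed null vectors, no two of them proportional, with
$p_1+p_2=p_3+p_4$. Then
\[
(y+s_1p_1,\dots,y+s_4p_4;\,p_1,p_2,-p_3,-p_4)\in\WF(W_4)
\]
for every point $y$, all $s_1,s_2>0$ and all $s_3,s_4<0$, and $W_4$ is
not $C^1$ there (Theorem~\ref{mainthm}). No two of the four arguments
are lightlike separated. The result applies to the weakly coupled model
and, more generally, to any Euclidean invariant continuum limit with
bounded susceptibility, whatever the coupling. It follows that the
Wightman axioms imply neither the causal nor the lightlike microlocal
spectrum condition (Corollary~\ref{maincor}). We also show that the
causal condition does follow from the axioms in two dimensions, and for
$n\le3$ in any dimension, so that the counterexample has the least
possible dimension and number of points. In four dimensions, the setting
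of~\cite{BFK}, we have no interacting model to work with, and that case
is not decided here.

The proof tests $W_4$ on four beams of wavelength $h$ which focus at the
vertex. Near the focus, a Euclidean short distance estimate gives an
amplitude of order $h$. Away from it the beams are spacelike separated,
and locality reduces their propagation to a bound on the
K\"all\'en--Lehmann measure. An analytic continuation along the rays
then removes any restriction on their lengths. The three properties of
the model that we use are derived in an appendix from known correlation
inequalities.

\section{The causal microlocal spectrum condition}

We write the points of $d$-dimensional Minkowski space as $x=(t,\bx)$
and identify vectors with covectors through
$p\cdot x=-p^0t+\bp\cdot\bx$. The closed forward cone is $\Vp$, the
Fourier transform is $\hat f(p)=\int f(x)e^{-ip\cdot x}dx$, and
$\langle s\rangle=1+|s|$. Scalar products are linear in their second
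argument.

Let $\phi$ be a hermitian scalar Wightman field~\cite{SW} with vacuum
$\Omega$ and energy-momentum $(H,\bP)$, and let
$W_n=\langle\Omega,\phi(x_1)\cdots\phi(x_n)\Omega\rangle$. The operator
$\phi(f)$ changes the energy-momentum by an element of $\supp\hat f$.
By the spectrum condition, $\widehat{W}_n$ is supported in the cone
\begin{equation}\label{spectrum}
k_1+\dots+k_j\in\Vp\quad(j<n),\qquad k_1+\dots+k_n=0.
\end{equation}
Hence \eqref{spectrum} holds for every
$(x;k)\in\WF(W_n)$~\cite[Lemma~8.1.7]{Hormander}.

In Minkowski space parallel transport is trivial, and two points are
joined by a (future or past directed, possibly constant) causal curve
exactly when they are not spacelike separated. The causal version of the
condition of~\cite{BFK}, stated for all $d\ge2$
in~\cite[Sect.~2]{Sanders}, therefore takes the following form.

\begin{dfn}
Let $\Gamma^c_n$ be the set of $(x;k)$, with $k\ne0$, such that
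\begin{equation}\label{flow}
k_i=\sum_{j>i}k_{ij}-\sum_{j<i}k_{ji}\qquad(i=1,\dots,n)
\end{equation}
for some $k_{ij}\in\Vp$ which vanish whenever $x_i-x_j$ is spacelike.
The field satisfies the \emph{causal microlocal spectrum condition} if
$\WF(W_n)\subset\Gamma^c_n$ for all $n$.
\end{dfn}

The lightlike condition replaces $\Gamma^c_n$ by a subset. We first
settle the cases in which the axioms suffice.

\begin{prop}\label{positive}
If $d=2$ or $n\le3$, then $\WF(W_n)\subset\Gamma^c_n$ for every
hermitian scalar Wightman field.
\end{prop}

\begin{proof}
Let $(x;k)\in\WF(W_n)$. Draw an arrow $i\to j$ if $i<j$ and $x_i-x_j$ is
not spacelike, and call a set $I$ of vertices \emph{initial} if no arrow
enters it from outside. Near $x$, locality allows us to move all the
fields labelled by an initial set to the left of the others. Applying
\eqref{spectrum} in this new order gives
\begin{equation}\label{cut}
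\sum_{i\in I}k_i\in\Vp\quad\text{for every initial set }I.
\end{equation}

If $d=2$, then $\Vp$ is a quadrant in light-cone coordinates. By Gale's
theorem~\cite{Gale}, real numbers with sum zero, attached to the
vertices of a directed graph, are the net outflows of a non-negative
flow if their sum over each initial set is non-negative. Applying this
to the two components of the $k_i$ gives \eqref{flow}.

If $n\le3$, erase the arrow $1\to3$ when both $1\to2$ and $2\to3$ are
present. The initial sets are unchanged and the graph is now a forest.
Each component is initial and so is its complement, so the $k_i$ sum to
zero over each component. Thus \eqref{flow} has a unique solution on the
forest: $k_{ij}$ is the sum of the $k_l$ over the component of $i$ after
the arrow $i\to j$ is removed. This set is initial, and \eqref{cut}
gives $k_{ij}\in\Vp$.
\end{proof}

From now on $d=3$. The covectors of interest are the following.

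\begin{dfn}
A \emph{Landau point} is a covector $(x;k)$ with
\[
x_j=y+s_jp_j\quad(j=1,\dots,4),\qquad k=(p_1,p_2,-p_3,-p_4),
\]
where the $p_j$ are future directed null vectors, no two of them
proportional, $p_1+p_2=p_3+p_4$, $s_1,s_2>0$ and $s_3,s_4<0$.
\end{dfn}

For example, take $p_{1,2}=(1,\pm1,0)$ and $p_{3,4}=(1,0,\pm1)$. Since
$(x_i-x_j)^2=-2s_is_j\,p_i\cdot p_j$ and $p_i\cdot p_j<0$, the pairs
$x_1,x_2$ and $x_3,x_4$ are spacelike separated, and the four other
pairs are timelike separated.

\begin{lem}\label{outside}
No Landau point belongs to $\Gamma^c_4$.
\end{lem}

\begin{proof}
In \eqref{flow} we would have $k_{12}=k_{34}=0$, so that
$p_1=k_{13}+k_{14}$, $p_3=k_{13}+k_{23}$ and $p_4=k_{14}+k_{24}$. Null
rays are extreme rays of $\Vp$. Hence $k_{13}$ is a multiple of both
$p_1$ and $p_3$, and must vanish. In the same way $k_{14}=0$, which
contradicts $p_1\neq0$.
\end{proof}

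\section{Short distance properties of the field}

Let $\calU$ be the space of functions $u$ on $\bbR^2$ with
$\hat u\in C^\infty_c(\bbR^2\setminus\{0\})$, and let
$\omega=(-\Delta_{\bx})^{1/2}$. We denote by $S_n$ the Schwinger
functions of $\phi$ and use the superscript $\tr$ for truncated
functions. For distinct points of Euclidean $\bbR^3$ we set
\[
X(x)=\int_{\bbR^3}\prod_{j=1}^4\frac{1}{4\pi|x_j-y|}\,dy,\qquad
\varrho(x)=\min\{1,\ |x_i-x_j|\ (i\neq j)\}.
\]

\begin{dfn}\label{type}
A Wightman field on $\bbR^{1+2}$ is \emph{of $\Phi^4_3$ type}, with
coupling $\lambda>0$, if $W_n=0$ for odd $n$ and the following holds.
\begin{itemize}
\item[(H1)] There is a time zero field $\varphi$, a tempered
distribution on $\bbR^2$ with values in the bounded forms on the domain
of $H^{1/2}$, such that
$\phi(f)=\int e^{itH}\varphi(f(t,\cdot))e^{-itH}dt$. For real
$u\in\calU$ it satisfies
\[
\pm\varphi(u)\le H+\|\omega^{-1}u\|_2^2 .
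\]
\item[(H2)] The measure $\rho$ in the K\"all\'en--Lehmann representation
$\hat S_2(p)=\int(|p|^2+\mu)^{-1}d\rho(\mu)$ has total mass one, and
$\rho([\mu,\infty))\le C/\mu$ for $\mu>0$.
\item[(H3)] $|S_4^{\tr}(x)+6\lambda X(x)|\le C\varrho(x)^{-1/2}$.
\end{itemize}
\end{dfn}

Proposition~\ref{model} in the appendix shows that the $\Phi^4_3$ field
has these properties. Until then $\phi$ is any field of $\Phi^4_3$ type.

For $0<h\le1$, consider the rescaled field $h^{1/2}\phi(hx)$, whose
energy-momentum is $(hH,h\bP)$. \emph{In the rest of this section and in
Sections~\ref{packets} and~\ref{amplitude}, the symbols $\phi$,
$\varphi$, $H$, $\bP$, $\rho$, $W_n$, $S_n$ refer to the rescaled field,
and constants do not depend on $h$.} The inequality in (H1) is invariant
under this rescaling. Applying it to the normalized real and imaginary
parts of $u\in\calU$ gives
\begin{equation}\label{phibound}
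\|(H+1)^{-1/2}\varphi(u)(H+1)^{-1/2}\|\le2\|\omega^{-1}u\|_2 .
\end{equation}
Since $X$ is homogeneous of degree $-1$, (H2) and (H3) become
\begin{gather}
\rho([\mu,\infty))\le\min(1,Ch^2/\mu),\label{tail}\\
|S_4^{\tr}(x)+6\lambda hX(x)|\le Ch^{3/2}\quad\text{if }\varrho(x)=1.
\label{four}
\end{gather}
We shall use the K\"all\'en--Lehmann representation in the form
\begin{equation}\label{KL}
\langle\varphi(u)\Omega,F(H,\bP)\varphi(v)\Omega\rangle
=\int\! d\rho(\mu)\!\int F(\omega_\mu,\bq)\,
\overline{\hat u(\bq)}\hat v(\bq)\,\frac{d\bq}{(2\pi)^2\,2\omega_\mu},
\end{equation}
where $\omega_\mu=(|\bq|^2+\mu)^{1/2}$.

\section{Wave packets and locality}\label{packets}

Fix the momenta $p_1,\dots,p_4$ of a Landau point, in a Lorentz frame
where $\bp_1+\bp_2\ne0$. Let $K_j\subset\bbR^2$ be the closed disc with
center $\bp_j$ and radius $\delta$. We take $\delta$ so small that
$|\bp_j|>2\delta$, that the arcs $D_j=\{\bq/|\bq|:\bq\in K_j\}$ are
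pairwise disjoint, and that neither $K_1+K_2$ nor $K_3+K_4$ contains
$0$. Let $\calU_j$ be the set of $u\in\calU$ with
$\supp\hat u\subset K_j$, and write $u^s=e^{-is\omega}u$. Constants may
depend on these packets, unless norms of the packets appear in the
estimate.

\subsection{Creation operators}

Choose $\chi\in C_c^\infty((-\delta,\delta))$ with $\chi(0)=1$, and
define $\kappa$ by $\int\kappa(s)e^{is\xi}ds=\chi(\xi)$. For
$u\in\calU_j$ and $t\in\bbR$ we set
\[
f_{u,t}(s,\bx)=\kappa(s-t)\,u^s(\bx),\qquad A_t(u)=\phi(f_{u,t}).
\]
These are the creation operators of Haag--Ruelle
theory~\cite{Ruelle,Hepp}, built here from massless waves. We have
\begin{equation}\label{fhat}
\hat f_{u,t}(p)=\hat u(\bp)\,\chi(p^0-|\bp|)\,e^{it(p^0-|\bp|)}.
\end{equation}
The energy is positive on the support of this function. Thus, in terms
of the non-negative operator $\Xi=H-|\bP|$,
\begin{equation}\label{onvacuum}
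A_t(u)^*\Omega=0,\qquad
A_t(u)\Omega=e^{it\Xi}\chi(\Xi)\varphi(u)\Omega .
\end{equation}
The last formula defines $A_z(u)\Omega$ for $\mathrm{Im}\,z\ge0$, and
this vector is holomorphic in the open half-plane.

\begin{lem}\label{oneleg}
Let $u\in\calU_j$.
\begin{itemize}
\item[(i)] If $\psi$ lies in the domain of the field and has energy at
most $R$, then $\|A_t(u)\psi\|+\|A_t(u)^*\psi\|\le C_R\|\psi\|$ for all
real $t$.
\item[(ii)] For $t>0$,
$\|\min(1,t\Xi)\varphi(u)\Omega\|\le Cht^{1/2}\|u\|_2$.
\item[(iii)] For $z,z'$ in the closed upper half-plane,
\[
\|A_z(u)\Omega-A_{z'}(u)\Omega\|\le Ch|z-z'|^{1/2}.
\]
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{fhat}, both operators change the energy by a bounded amount.
Since $\|\omega^{-1}u^s\|_2$ does not depend on $s$, (i) follows from
\eqref{phibound}. On $K_j$ we have $0\le\omega_\mu-|\bq|\le C\mu$, and
by \eqref{tail}
\[
\int\min(1,t^2\mu^2)\,d\rho(\mu)
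=\int_0^{1/t}2t^2\mu\,\rho([\mu,\infty))\,d\mu\le Ch^2t .
\]
With \eqref{KL} this proves (ii). Item (iii) follows from (ii), because
$|e^{iz\xi}-e^{iz'\xi}|\le\min(2,|z-z'|\xi)$ for $\xi\ge0$.
\end{proof}

We need a second kind of two-particle vector, whose scalar products are
Schwinger functions. For $u\in\calU_i$ and $v\in\calU_j$ let
\[
J(u,v)=e^{-H}\varphi(e^{\omega}u)\,e^{-H}\varphi(e^{2\omega}v)\Omega,
\qquad J_t(u,v)=e^{itH}J(u^t,v^t).
\]
These vectors exist by \eqref{phibound}. They can also be written with
real time fields. Choose $\theta\in\calS(\bbR)$ with
$\int\theta(s)e^{is\xi}ds=e^{-\xi}$ for $\xi\ge-R$, where $R$ is larger
than twice the maximum of $|\bq|$ on the four discs. Then
\begin{equation}\label{realtime}
J_t(u,v)=\int\theta(s-t)\theta(s'-s)\,u^s(\bx)v^{s'}(\bx')\,
\phi(s,\bx)\phi(s',\bx')\Omega .
\end{equation}
Indeed, the right hand side only depends on the Fourier transform of the
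test function near the set where $p'^0\ge0$ and $p^0+p'^0\ge0$. There,
this transform equals
\[
e^{(it-1)(p^0+p'^0)}\,e^{-p'^0}\,
e^{(1-it)|\bp|}\hat u(\bp)\,e^{(2-it)|\bp'|}\hat v(\bp'),
\]
and $p'^0$, $p^0+p'^0$ are the energies after the action of one and of
two fields.

\subsection{Separation of the beams}

\begin{lem}\label{waves}
Let $u\in\calU_j$. For every $N$ and every derivative $\partial^\alpha$
in $(s,\bx)$:
\begin{itemize}
\item[(i)] $|\partial^\alpha u^s(\bx)|\le C\langle|\bx|-|s|\rangle^{-N}$;
\item[(ii)] $|\partial^\alpha u^s(\bx)|\le C(|s|+|\bx|)^{-N}$ if $\bx/s$
lies outside a fixed neighborhood of $D_j$ in $\bbR^2$;
\item[(iii)] $\|u^s\|_1\le C\langle s\rangle^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
Derivatives of $u^s$ are waves of the same kind, so we take $\alpha=0$.
Item (ii) is the non-stationary phase estimate for the phase
$\bx\cdot\bq-s|\bq|$. The identity
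\[
(s^2+\Delta_\bq)(e^{-is|\bq|}\hat u)
=e^{-is|\bq|}\big(\Delta\hat u-is(2\partial_{|\bq|}+|\bq|^{-1})\hat u\big)
\]
shows by induction that $(s^2-|\bx|^2)^Nu^s=\sum_{l\le N}s^lv_l^s$ with
$v_l\in\calU_j$. Hence $\langle|\bx|-|s|\rangle^Nu^s$ is bounded in
$L^\infty$ and in $L^2$ for $|s|\ge1$, and for $|s|\le1$ this is clear.
The $L^\infty$ bound is (i), and the $L^2$ bound gives (iii) by the
Cauchy--Schwarz inequality.
\end{proof}

We call a quantity \emph{negligible} if it is $O(h^N)$ for every $N$,
and we fix the intermediate time
\[
T=h^{-1/24}.
\]
The next lemma is a finite time form of an argument from scattering
theory, used by Hepp~\cite{Hepp} for disjoint velocities and by
Buchholz~\cite{Buchholz} for massless particles.

\begin{lem}\label{locality}
Let $u\in\calU_i$, $v\in\calU_j$, $w\in\calU_l$ with $i,j,l$ distinct,
and let $M>0$. Then the vectors
\[
[A_t(u),A_{t'}(v)]\Omega,\qquad
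A_{t''}(w)^*A_t(u)A_{t'}(v)\Omega,\qquad
A_{t''}(w)^*J_t(u,v)
\]
are negligible, uniformly over times $t,t',t''$ which have the same sign
and moduli in $[T,M/h]$.
\end{lem}

\begin{proof}
Choose disjoint closed arcs $D'_j$ containing the $D_j$ in their
interiors, and define the beams
\[
B_j^\pm=\{(s,\bx):\ \pm s\ge T/2,\ \ \big||\bx|-|s|\big|\le T^{1/2},\ \
\pm\bx/|\bx|\in D_j'\}.
\]
Let $(s,\bx)$ and $(s',\bx')$ lie in different beams with the same sign.
The angle between $\bx$ and $\bx'$ is bounded below. Hence, with a fixed
$c>0$ and for small $h$,
\[
|\bx-\bx'|^2-(s-s')^2\ge css'-4T^{1/2}(|s|+|s'|)
\ge(c-16T^{-1/2})ss'>0 ,
\]
so the two beams are spacelike separated.

Let $\pm$ be the sign of $t$. Multiply $f_{u,t}$ by a cutoff with
uniformly bounded derivatives, supported in $B_i^\pm$, and equal to $1$
where $|s-t|\le T/4$, $||\bx|-|s||\le T^{1/2}/2$ and $\pm\bx/|\bx|$ lies
in a fixed neighborhood of $D_i$. Where one of these conditions fails,
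the decay of $\kappa$ or Lemma~\ref{waves} provides any power of $1/T$.
The change is therefore negligible in every Schwartz seminorm. In the
same way, the test function in \eqref{realtime} is supported in
$B_i^\pm\times B_j^\pm$ up to a negligible term.

The seminorms of all these test functions, and the bounds on the
rescaled Wightman distributions, grow at most like a power of $1/h$.
Thus the cutoffs change the three vectors negligibly. With the cutoffs,
the commutator vanishes and $A_{t''}(w)^*$ can be moved next to the
vacuum. We then remove the cutoff from this operator and use
\eqref{onvacuum}.
\end{proof}

\section{The two-particle amplitude}\label{amplitude}

Fix $u_j\in\calU_j$ for $j=1,\dots,4$. For $\tau$ in the orthant
$\calO=\{\tau_1,\tau_2>0,\ \tau_3,\tau_4<0\}$ we define
\begin{gather*}
\Psi^\rout=A_{\tau_2/h}(u_2)A_{\tau_1/h}(u_1)\Omega,\qquad
\Psi^\rin=A_{\tau_3/h}(u_3)A_{\tau_4/h}(u_4)\Omega,\\
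\Theta_h(\tau)=h^{-1}\langle\Psi^\rout,\Psi^\rin\rangle .
\end{gather*}
The $\tau_j$ are the times at which the fields act in the original
units. We also set $E_\rout=|\bq_1|+|\bq_2|$, $E_\rin=|\bq_3|+|\bq_4|$,
and
\begin{gather*}
d\nu=(2\pi)^2\delta(\bq_1+\bq_2-\bq_3-\bq_4)
\prod_{j=1}^4\frac{d\bq_j}{(2\pi)^2\,2|\bq_j|},\\
\calI=2\pi\int\overline{\hat u_1(\bq_1)\hat u_2(\bq_2)}\,
\hat u_3(\bq_3)\hat u_4(\bq_4)\,\delta(E_\rout-E_\rin)\,d\nu .
\end{gather*}
At fixed $\bq_3$, $\bq_4$ and $\bq_1+\bq_2$, the gradient of
$E_\rout-E_\rin$ with respect to $\bq_1$ is
$\bq_1/|\bq_1|-\bq_2/|\bq_2|$. It does not vanish on the support of the
integrand, so $\calI$ is well defined. Our main estimate compares
$\Theta_h$ with the Born term $-6i\lambda\calI$.

\begin{prop}\label{born}
There is a constant $C$ such that, for all $\tau\in\calO$,
\[
\limsup_{h\to0}|\Theta_h(\tau)+6i\lambda\calI|\le C|\tau| .
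\]
\end{prop}

\paragraph{Plan of the proof.}
We compare $\Psi^\rin$ and $\Psi^\rout$ with
\[
J^\rin_t=J_t(u_3,u_4),\qquad J^\rout_t=J_t(u_2,u_1).
\]
The differences have norm of order $(h|\tau|)^{1/2}$, which is much
larger than the amplitude we want to compute. We therefore compare the
incoming vector with $J^\rin_T$, located after the collision, and the
outgoing vector with $J^\rout_{-T}$, located before it. With this choice
locality removes the cross terms, and only the product of the two
differences is left as an error.

\subsection{The collision region}

In this subsection a \emph{pair} is an element of
$\calU_3\times\calU_4$ or of $\calU_2\times\calU_1$. We have
$\partial_tJ_t(u,v)=ie^{itH}Z(u^t,v^t)$, where
\[
Z(u,v)=HJ(u,v)-J(\omega u,v)-J(u,\omega v).
\]
Given two pairs $(u',v')$, $(u,v)$ and a function $a$ of
$\bq_1,\dots,\bq_4$, we write
\begin{gather*}
[a]=\int a\,\overline{\hat v'(\bq_1)\hat u'(\bq_2)}\,
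\hat u(\bq_3)\hat v(\bq_4)\,d\nu,\\
\Pi=\|u\|_1\|v\|_1\|u'\|_1\|v'\|_1 .
\end{gather*}

\begin{lem}\label{euclid}
For every pair, $\|Z(u,v)\|\le Ch^{2/3}\|u\|_1\|v\|_1$. Moreover, there
are smooth functions $a,b$ of the non-zero momenta $\bq_j$, with $b=1$
where $E_\rout=E_\rin$, such that
\begin{align*}
\langle J(u',v'),J(u,v)\rangle&=-6\lambda h[a]+O(h^{4/3}\Pi),\\
\langle J(u',v'),Z(u,v)\rangle&=6\lambda h[b]+O(h^{4/3}\Pi)
\end{align*}
for $(u',v')\in\calU_2\times\calU_1$ and $(u,v)\in\calU_3\times\calU_4$.
\end{lem}

\begin{proof}
\emph{Step 1.} Take any two pairs and, for $0\le\sigma\le1$, let
\[
g(\sigma)=\langle J(u',v'),e^{-\sigma H}J(u,v)\rangle .
\]
This is $S_4$ at the Euclidean times $2+\sigma$, $1+\sigma$, $-1$, $-2$,
integrated against $\overline{e^{2\omega}v'}$,
$\overline{e^{\omega}u'}$, $e^\omega u$, $e^{2\omega}v$. The times differ
by at least $1$, so \eqref{four} applies. Note that smooth Fourier
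multipliers are bounded on $\calU_j$ for the $L^1$ norm, and that this
norm controls the $L^2$ norm.

By the choice of the discs, the only product of two-point functions
which can contribute pairs $u'$ with $u$ and $v'$ with $v$. In it we
replace $\omega_\mu$ by $|\bq|$. By \eqref{tail} and \eqref{KL}, the
error is at most $C\Pi\int\min(1,\mu)d\rho\le Ch^{3/2}\Pi$, and the
result is
\[
g_0(\sigma)=\langle u',(2\omega)^{-1}e^{-\sigma\omega}u\rangle_{L^2}\,
\langle v',(2\omega)^{-1}e^{-\sigma\omega}v\rangle_{L^2}.
\]
The spatial Fourier transform of $(4\pi|x|)^{-1}$ is
$e^{-|t||\bq|}/(2|\bq|)$. The contribution of $X$ is therefore
$[L_\sigma]$, where $L_\sigma=\int\gamma_\rin(s)\gamma_\rout(\sigma-s)ds$
and
\begin{align*}
\gamma_\rin(s)&=\exp\big(|\bq_3|(1-|s+1|)+|\bq_4|(2-|s+2|)\big),\\
\gamma_\rout(s)&=\exp\big(|\bq_2|(1-|s+1|)+|\bq_1|(2-|s+2|)\big).
\end{align*}
Altogether,
\begin{equation}\label{gexp}
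g(\sigma)=g_0(\sigma)-6\lambda h[L_\sigma]+r(\sigma),\qquad
|r(\sigma)|\le Ch^{3/2}\Pi .
\end{equation}

\emph{Step 2.} For $s\ge-1$ we have $\gamma_\rin(s)=e^{-E_\rin s}$ and
$\gamma_\rout(s)=e^{-E_\rout s}$. Thus $(\partial_s+E_\rin)\gamma_\rin$
is supported in $s\le-1$ and, for $\sigma\ge0$,
\begin{equation}\label{ode}
(\partial_\sigma+E_\rin)L_\sigma=b\,e^{-E_\rout\sigma},\qquad
b=\int_{-\infty}^{-1}e^{E_\rout s}(\partial_s+E_\rin)\gamma_\rin\,ds .
\end{equation}
The functions $a=L_0$ and $b$ are smooth. If $E_\rout=E_\rin$, the last
integrand is the derivative of $e^{E_\rin s}\gamma_\rin(s)$, and $b=1$.

\emph{Step 3.} Every derivative of $g$ is $O(\Pi)$ on $[0,1]$, by
\eqref{phibound} and the factors $e^{-H}$ in $J$. The same holds for
$g_0$, and for $[L_\sigma]$ by \eqref{ode}. It thus holds for $r$, and
the interpolation inequality for derivatives gives
\[
\|r\|_{C^2}\le C\|r\|_{C^0}^{8/9}\|r\|_{C^{18}}^{1/9}\le Ch^{4/3}\Pi .
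\]
So \eqref{gexp} can be differentiated twice, with an error
$O(h^{4/3}\Pi)$. Replacing $J$ by $Z$ on the right of the scalar product
annihilates $g_0$ and acts on $L_\sigma$ as $-(\partial_\sigma+E_\rin)$.
The same replacement on the left acts as $-(\partial_\sigma+E_\rout)$.
By \eqref{ode}, the two together annihilate $L_\sigma$, which gives
$\|Z(u,v)\|^2\le Ch^{4/3}\|u\|_1^2\|v\|_1^2$. In the two other formulas
$g_0=0$, and they follow by setting $\sigma=0$.
\end{proof}

Lemmas~\ref{euclid} and \ref{waves}(iii) show that, for a fixed pair,
\begin{equation}\label{drift}
\|\partial_tJ_t(u,v)\|\le Ch^{2/3}\langle t\rangle .
\end{equation}
In particular, $J_t(u,v)$ varies by $O(h^{2/3}T^2)=O(h^{7/12})$ on
$[-T,T]$.

\begin{lem}\label{core}
$\langle J^\rout_{-T},J^\rin_T\rangle=6i\lambda h\calI+O(h^{7/6})$.
\end{lem}

\begin{proof}
By \eqref{drift},
\[
\langle J^\rout_{-T},J^\rin_T\rangle
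=\langle J^\rout_{-T},J^\rin_{-T}\rangle
+\int_{-T}^T\langle J^\rout_t,\partial_tJ^\rin_t\rangle\,dt+O(h^{7/6}).
\]
We apply Lemma~\ref{euclid} to the packets $u_j^t$, for which
$\Pi\le CT^2$. With brackets now referring to the $u_j$, the right hand
side equals
\[
-6\lambda h\big[ae^{-iT(E_\rout-E_\rin)}\big]
+6i\lambda h\int_{-T}^T\big[be^{it(E_\rout-E_\rin)}\big]dt+O(h^{7/6}).
\]
Since $E_\rout-E_\rin$ has no critical point on the support, the
brackets are rapidly decreasing functions of $T$ and of $t$. The first
term is thus negligible, and the integral can be extended to $\bbR$. It
then equals $2\pi[b\,\delta(E_\rout-E_\rin)]=\calI$.
\end{proof}

\subsection{Propagation over a finite distance}

\begin{lem}\label{compare}
Fix a pair $(u,v)$ and $M>0$. If $t,t'$ have the same sign and moduli in
$[T,M/h]$, and if $|t_0|\le T$, then
\[
\|A_t(u)A_{t'}(v)\Omega-J_{t_0}(u,v)\|
\le Ch(|t|+|t'|)^{1/2}+C_Mh^{7/12},
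\]
where $C$ does not depend on $M$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $t_1=\pm T$ have the sign of $t$. By
Lemma~\ref{oneleg}(i) and (iii), replacing $t'$ by $t_1$ costs
$Ch|t'|^{1/2}$. We then exchange the two operators by
Lemma~\ref{locality}, replace $t$ by $t_1$ in the same way, and exchange
them back. In view of \eqref{drift}, it remains to compare
$A_{t_1}(u)A_{t_1}(v)\Omega$ with $J_{t_1}(u,v)$.

\emph{Step 2.} The vector $\psi=A_{t_1}(v)\Omega$ has bounded energy,
and
\[
A_{t_1}(u)\psi=\int\kappa(s-t_1)\,e^{isH}\varphi(u^s)e^{-isH}\psi\,ds .
\]
After pairing with a vector of bounded energy, the integrand is entire
in $s$ and rapidly decreasing in horizontal strips. Moving the contour
to $\bbR+i$ gives
\[
A_{t_1}(u)\psi=\int\kappa(s-t_1+i)\,e^{isH}e^{-H}\varphi(e^\omega u^s)\,
e^{(1-is)H}\psi\,ds .
\]
By \eqref{onvacuum},
\[
e^{(1-is)H}\psi-e^{-H}\varphi(e^{2\omega}v^s)\Omega
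=F_s(\Xi)\,\varphi(e^\omega v^s)\Omega,
\]
where $F_s(\xi)=e^{(1-i(s-t_1))\xi}\chi(\xi)-e^{-\xi}$. For $\xi\ge0$ we
have $(1+\xi)|F_s(\xi)|\le C\langle s-t_1\rangle\min(1,\xi)$, and
$H\le\Xi+C$ on the vectors in question. By Lemma~\ref{oneleg}(ii), this
difference has norm $O(h\langle s-t_1\rangle)$ even after
$(H+1)^{1/2}$ is applied to it. So \eqref{phibound} yields
\[
A_{t_1}(u)A_{t_1}(v)\Omega=\int\kappa(s-t_1+i)\,J_s(u,v)\,ds+O(h).
\]
Finally $\int\kappa(s+i)ds=\chi(0)=1$, and
$\|J_s-J_{t_1}\|\le Ch^{7/12}\langle s-t_1\rangle^2$ by \eqref{drift}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{born}]
Fix $\tau\in\calO$, so that $|\tau_j|/h\ge T$ for small $h$. By
Lemma~\ref{locality}, the scalar products
\begin{align*}
\langle\Psi^\rout,J^\rin_T\rangle
&=\langle A_{\tau_1/h}(u_1)\Omega,\,A_{\tau_2/h}(u_2)^*J^\rin_T\rangle,\\
\langle J^\rout_{-T},\Psi^\rin\rangle
&=\langle A_{\tau_3/h}(u_3)^*J^\rout_{-T},\,A_{\tau_4/h}(u_4)\Omega\rangle
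\end{align*}
are negligible. Up to a negligible term we therefore have
\[
\langle\Psi^\rout,\Psi^\rin\rangle+\langle J^\rout_{-T},J^\rin_T\rangle
=\langle\Psi^\rout-J^\rout_{-T},\,\Psi^\rin-J^\rin_T\rangle .
\]
By Lemma~\ref{compare}, the right hand side is at most $Ch|\tau|+o(h)$
in modulus. We divide by $h$ and use Lemma~\ref{core}.
\end{proof}

\subsection{Continuation along the light rays}

Proposition~\ref{born} gives a lower bound only for small $\tau$, and
how small depends on the packets. The next result removes this
restriction.

\begin{prop}\label{continuation}
If $\Theta_h(\tau)\to0$ as $h\to0$ for every $\tau$ in a non-empty open
subset of $\calO$, then $\calI=0$.
\end{prop}

\begin{proof}
We may assume that the open set is a product of intervals
$I_1\times\dots\times I_4$. Fix $\tau_j\in I_j$ for $j\le3$, and set
$\Psi'=A_{-T}(u_2)A_{-T}(u_1)\Omega$. By Lemma~\ref{compare}, both
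$\Psi^\rout$ and $\Psi'$ are within $O(h^{1/2})$ of $J^\rout_0$. They
have bounded energy, and $A_{\tau_3/h}(u_3)^*\Psi'$ is negligible by
Lemma~\ref{locality}. So Lemma~\ref{oneleg}(i) gives
\[
\|A_{\tau_3/h}(u_3)^*\Psi^\rout\|\le Ch^{1/2}.
\]
The function
\[
\vartheta_h(z)=h^{-1}\langle A_{\tau_3/h}(u_3)^*\Psi^\rout,\,
A_{z/h}(u_4)\Omega\rangle
\]
is holomorphic for $\mathrm{Im}\,z>0$ and equals
$\Theta_h(\tau_1,\tau_2,\tau_3,z)$ for real $z<0$. By
Lemma~\ref{oneleg}(iii),
\[
|\vartheta_h(z)-\vartheta_h(z')|\le C|z-z'|^{1/2}
\]
on the closed half-plane, uniformly in $h$. Since $\vartheta_h\to0$ on
$I_4$, Ascoli's theorem applies. Every limit point as $h\to0$ is
holomorphic, continuous up to the real axis, and zero on $I_4$. By the
reflection principle it is identically zero. Hence $\Theta_h\to0$ on
$I_1\times I_2\times I_3\times(-\infty,0)$.

Exchanging the two operators in $\Psi^\rin$ or in $\Psi^\rout$ changes
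$\Theta_h$ negligibly, so the same argument applies to $\tau_3$. It
applies to $\tau_1$ and $\tau_2$ after complex conjugation, with
$A_T(u_3)A_T(u_4)\Omega$ in place of $\Psi'$. Enlarging the four
intervals one after the other, we find that $\Theta_h\to0$ on all of
$\calO$. Proposition~\ref{born} now gives $6\lambda|\calI|\le C|\tau|$
for every $\tau\in\calO$, and we let $\tau$ tend to $0$.
\end{proof}

\section{The wave front set of the four-point distribution}

We now return to the original field.

\begin{thm}\label{mainthm}
Let $\phi$ be a Wightman field of $\Phi^4_3$ type and let $(x;k)$ be a
Landau point. Then $(x;k)\in\WF(W_4-w)$ for every function $w$ of class
$C^1$. In particular $(x;k)\in\WF(W_4)$, and $W_4$ is not $C^1$ in any
neighborhood of $x$. The same is true of $W_4^{\tr}$.
\end{thm}

\begin{proof}
By Poincar\'e invariance we may assume that $y=0$ and
$\bp_1+\bp_2\neq0$. Suppose that $(x;k)\notin\WF(W_4-w)$. Then there is
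$\zeta\in C_c^\infty(\bbR^{12})$, equal to $1$ near $x$, such that the
Fourier transform of $\zeta(W_4-w)$ decreases rapidly in a conic
neighborhood of $k$. Take $\delta$ small and choose $u_j\in\calU_j$ with
$\hat u_j\ge0$ and $\hat u_j(\bp_j)>0$. Since $p_1+p_2=p_3+p_4$, we have
$\calI>0$.

Undoing the rescaling gives $h\Theta_h(\tau)=W_4(F_h)$, where
\[
F_h=\overline{f_1}\otimes\overline{f_2}\otimes f_3\otimes f_4,\qquad
f_j=h^{-5/2}f_{u_j,\tau_j/h}(\,\cdot\,/h).
\]
This test function has three properties. First, $\|F_h\|_1\le C$ by
Lemma~\ref{waves}(iii). Secondly, by \eqref{fhat}, $\hat F_h$ is
supported within a distance $O(\delta/h)$ of $-k/h$. Thirdly, by
Lemma~\ref{waves} and the decay of $\kappa$, each $f_j$ is negligible in
the Schwartz seminorms outside any neighborhood of
$\{\tau_j\}\times\tau_jD_j$.

Let $\tau$ range over a small neighborhood of $(x_1^0,\dots,x_4^0)$.
Since $x_j=x_j^0(1,\bp_j/|\bp_j|)$ and $\delta$ is small, the third
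property shows that $W_4((1-\zeta)F_h)$ is negligible. The first two
properties and Parseval's formula show that $(W_4-w)(\zeta F_h)$ is
negligible. We claim that
\begin{equation}\label{littleo}
\int\zeta wF_h=o(h).
\end{equation}
Given $\varepsilon>0$, choose $w'\in C_c^\infty$ with
$\|\zeta w-w'\|_{C^1}\le\varepsilon$. The integral $\int w'F_h$ is again
negligible. Since $\bp_4\cdot\bq>0$ on $K_4$, we can write
$u_4=\bp_4\cdot\nabla v$ with $v\in\calU_4$. Then
$F_h=h\,\bp_4\cdot\nabla_{\bx_4}F_h'$ with $\|F'_h\|_1\le C$, and an
integration by parts gives $|\int(\zeta w-w')F_h|\le C\varepsilon h$.
This proves \eqref{littleo}.

Thus $\Theta_h\to0$ on a non-empty open subset of $\calO$, which
contradicts Proposition~\ref{continuation}. The same proof applies to
$W_4^{\tr}$, because $W_4^{\tr}(F_h)=W_4(F_h)$: the products of
two-point distributions vanish on $F_h$ by \eqref{onvacuum} and the
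disjointness of the discs $K_j$.
\end{proof}

Together with Lemma~\ref{outside}, Proposition~\ref{positive} and
Proposition~\ref{model} below, this gives

\begin{cor}\label{maincor}
The weakly coupled $\Phi^4_3$ field satisfies the Wightman axioms, but
$\WF(W_4)\not\subset\Gamma^c_4$. It satisfies neither the causal nor the
lightlike microlocal spectrum condition. No scalar Wightman field
violates the causal condition in a lower dimension or with fewer points.
\end{cor}

Since the $s_j$ can be arbitrarily small, the two conditions fail in
every non-empty open region of spacetime.

\section{Appendix: Estimates for the $\Phi^4_3$ model}

\subsection{The model and its correlation inequalities}

Let $\Lambda=(\epsilon\bbZ/\ell\bbZ)^3$, where $\epsilon\le1\le\ell$ and
$\ell/\epsilon$ is an even integer. On $\Lambda$ we write $\int$ for
$\epsilon^3\sum_x$, and $\int_p$ for $\ell^{-3}\sum_p$ over the dual
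lattice. The distance to the origin is $|x|$, and $q(p)$ is the symbol
of $-\Delta_\epsilon$, where $\Delta_\epsilon$ is the lattice Laplacian.
The function $G=(1-\Delta_\epsilon)^{-1}\delta$ satisfies
$0\le G\le C/|x|$. For $\lambda>0$ and $m\in\bbR$, the lattice model is
the probability measure with density proportional to
\[
\exp\Big(-\int\Big[\tfrac12\Phi(-\Delta_\epsilon\Phi)
+\tfrac\lambda4\Phi^4
+\tfrac12\big(m-3\lambda G(0)+6\lambda^2\|G\|_3^3\big)\Phi^2\Big]\Big).
\]
Let $S(x)=\langle\Phi(0)\Phi(x)\rangle$, and let $U$ be the truncated
four-point function. We use three known inequalities.
\begin{itemize}
\item[(a)] \emph{The Griffiths and Gaussian
inequalities}~\cite{GJ,Newman}: the moments are non-negative and bounded
by those of the Gaussian measure with covariance $S$.
\item[(b)] \emph{Gaussian domination}~\cite{FSS}:
$\langle e^{\Phi(F)}\rangle\le
\exp\frac12\int F(-\Delta_\epsilon)^{-1}F$ for real $F$ of mean zero. In
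particular $0\le q\hat S\le1$.
\item[(c)] \emph{The skeleton inequalities}~\cite{BFSskel,BFS}:
\[
0\le U(x)+6\lambda\int\prod_{j=1}^4S(x_j-y)\,dy
\le18\lambda^2(Y_{12|34}+Y_{13|24}+Y_{14|23}),
\]
where
\[
Y_{ij|kl}=\iint S(x_i-y)S(x_j-y)S(y-z)^2S(x_k-z)S(x_l-z)\,dy\,dz .
\]
\end{itemize}

By a \emph{$\Phi^4_3$ field} we mean the field of a Euclidean invariant
limit of these measures, at fixed $\lambda$ and $m$, along a sequence
$\epsilon\to0$, $\ell\to\infty$ on which the susceptibility $\|S\|_1$
stays bounded. By (a), the moments converge and the limit satisfies
$|\langle e^{\Phi(F)}\rangle|\le\exp(C\|F\|_2^2)$. It is reflection
positive, and so defines a Wightman field by the reconstruction theorem
of~\cite[Chap.~19]{GJ}.

The weakly coupled model of Feldman and Osterwalder~\cite{FO} and of
Magnen and S\'en\'eor~\cite{MS} is such a limit. For $m=1$ and small
$\lambda$, the susceptibility is bounded uniformly in $\epsilon$ and
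$\ell$ (\cite{BFS}, and \cite[Sect.~4]{BD} for the torus). The
convergence of lattice approximations is proved in~\cite{Park,HM}, and
the Osterwalder--Schrader axioms for the infinite volume limit of the
periodic measures are also established in~\cite{DHYZ}. The different
conventions for the counterterms amount to a shift of $m$ by
$O(\lambda)$, which can be removed by a dilation.

\begin{prop}\label{model}
Every $\Phi^4_3$ field is of $\Phi^4_3$ type, with coupling $\lambda$.
\end{prop}

The odd moments vanish by symmetry. We check (H1), (H2) and (H3) in the
next three subsections, where constants are uniform along the sequence.

\subsection{The bound on the time zero field}

Bounds like the one in (H1) are known as gradient bounds
(see~\cite{Herbst,FSS}), and we recall the argument. The reconstruction
in~\cite[Chap.~19]{GJ} provides the forms $\varphi(u)$ and the formula
for $\phi(f)$. It also provides the Feynman--Kac formula: for real $u$,
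translation by $t$ followed by multiplication by
$\exp\Phi(1_{[0,t]}\otimes u)$ induces a self-adjoint semigroup
$e^{-tH(u)}$, and $H(u)=H-\varphi(u)$ as forms.

In the limit, (b) gives
$\langle e^{\Phi(\mathrm{div}\,V)}\rangle\le\exp\frac12\|V\|_2^2$ for
real test vector fields $V$. Let $u\in\calU$ be real. By approximation
we may take for $V$ the spatial vector field
$-1_{[-t,t]}\otimes\nabla\omega^{-2}u$. If $\psi$ is the vector defined
by a bounded function of the field at positive times, we obtain
\[
\|e^{-tH(u)}\psi\|^2\le C_\psi\langle e^{\Phi(1_{[-t,t]}\otimes u)}\rangle
\le C_\psi\exp(t\|\omega^{-1}u\|_2^2).
\]
Such vectors are dense, so the spectral theorem gives
$H(u)\ge-\frac12\|\omega^{-1}u\|_2^2$. Applied to $\pm u$, this proves
(H1).

\subsection{The tail of the K\"all\'en--Lehmann measure}

The first two steps follow the method of Brydges, Fr\"ohlich and
Sokal~\cite{BFS}. The last two extract the tail of $\rho$ without a
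logarithmic loss, which Proposition~\ref{born} could not afford.

\emph{Step 1.} By (b) and the bound on the susceptibility,
$\hat S\le C(1+|p|^2)^{-1}$. The Hausdorff--Young inequality and
interpolation give
\begin{equation}\label{La}
\|S\|_\alpha+\|G\|_\alpha\le C_\alpha\qquad(1\le\alpha<3).
\end{equation}
Setting three arguments equal in (c), we find
\[
\langle\Phi(x)^3\Phi(0)\rangle=3S(0)S(x)-6\lambda(S^3*S)(x)+r(x),
\]
with $0\le r\le54\lambda^2Q*S$ and $Q=S\,(S^2*S^2)$. The inequalities of
H\"older and Young give $\|Q\|_1\le\|S\|_{5/2}^5\le C$ and
$\|r\|_3\le C\|S\|_{18/7}^6\le C$. The Schwinger--Dyson equation,
obtained by integrating by parts in $\Phi(x)$, now reads
\begin{equation}\label{SD}
1-q\hat S=(m_*+6\lambda^2\Sigma)\hat S+\lambda\hat r,
\end{equation}
where
\begin{gather*}
\Sigma(p)=\int S(x)^3(1-\cos p\cdot x)\,dx,\\
m_*=m+3\lambda(S(0)-G(0))+6\lambda^2(\|G\|_3^3-\|S\|_3^3).
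\end{gather*}

\emph{Step 2.} At $p=0$, \eqref{SD} gives
$m_*\ge-54\lambda^3\|Q\|_1\ge-C$. Let $D=\int_p|\hat S-\hat G|$, so that
$\|S-G\|_\infty\le D$. Since $\hat S\le\min(C,1/q)$, the positive part
of $\hat S-\hat G$ is at most $C(1+|p|)^{-4}$. Hence
$D\le C+G(0)-S(0)$. Moreover, by \eqref{La},
\[
\big|\|G\|_3^3-\|S\|_3^3\big|\le D^{1/2}\int(S+G)^{5/2}\le CD^{1/2}.
\]
It follows that $-C\le m_*\le C-3\lambda D+CD^{1/2}$, and therefore
\begin{equation}\label{sup}
|m_*|\le C,\qquad\|S-G\|_\infty\le D\le C .
\end{equation}
In particular $S\le C(1+|x|^{-1})$. In the limit $G$ becomes
$e^{-|x|}/(4\pi|x|)$, and
$4\pi|x|S(x)=\int e^{-\sqrt\mu|x|}d\rho(\mu)$. Letting $x\to0$ in
\eqref{sup} shows that $\rho$ has total mass one.

\emph{Step 3.} We go back to the lattice and multiply \eqref{SD} by $q$:
\begin{equation}\label{SDq}
q(1-q\hat S)=6\lambda^2\Sigma+\lambda q\hat r+m_*q\hat S
-6\lambda^2(1-q\hat S)\Sigma .
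\end{equation}
Let $\beta\ge0$ be a non-zero even test function supported in
$1<|p|<2$. For $R\ge1$ set $\beta_R(p)=R^{-3}\beta(p/R)$ and
$\eta_R=\beta_{2R}-\beta_R$. We claim that
\begin{equation}\label{dyadic}
\Big|\int_p\eta_R\,q(1-q\hat S)\Big|\le C\qquad\text{if }\epsilon R\le1/2 .
\end{equation}
By Poisson's formula, $K(x)=\int_p\eta_Re^{ip\cdot x}$ is the
periodization of $K_0(Rx)$, where $K_0$ is a fixed Schwartz function
with $K_0(0)=0$. Hence $|\nabla K|\le CR$, $|K(0)|\le C(R\ell)^{-4}$ and
$|K|+R^{-2}|\Delta_\epsilon K|\le C\langle R|x|\rangle^{-4}$. Since
$|x|\le\ell$, these bounds imply
\[
|K(0)-K(x)|\le C\min\big(R|x|,(R|x|)^{-1}\big),\qquad
\|\Delta_\epsilon K\|_{3/2}\le C .
\]
We can now bound the four terms of \eqref{SDq}.
\begin{itemize}
\item The integral $\int_p\eta_R\Sigma=\int S^3(K(0)-K)$ is bounded,
because $S^3\le C|x|^{-3}$ for $|x|\le1$ and $S^3\le CS$ for $|x|\ge1$.
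\item We have
$|\int_p\eta_Rq\hat r|\le\|r\|_3\|\Delta_\epsilon K\|_{3/2}\le C$.
\item The function $m_*q\hat S$ is bounded, and $\int_p|\eta_R|\le C$.
\item On the support of $\eta_R$ we have
$0\le\Sigma\le CR\int S^3\min(1,|x|)\le CR$. Since
$1-q\hat S=\hat G+q(\hat G-\hat S)$, the last term contributes at most
$CR(R^{-2}+R^{-1}D)\le C$.
\end{itemize}
This proves \eqref{dyadic}.

\emph{Step 4.} The integral in \eqref{dyadic} is an affine function of
$S$, in which $S$ is tested against $\Delta_\epsilon^2K$, so the bound
passes to the limit. There $q(1-q\hat S)$ becomes
$g(p)=\int\mu|p|^2(|p|^2+\mu)^{-1}d\rho(\mu)$, and we obtain
$\int\beta_R(p)(g(2p)-g(p))\,dp\le C$. For $R\le|p|\le2R$,
\[
g(2p)-g(p)=\int\frac{3\mu^2|p|^2\,d\rho(\mu)}{(|p|^2+\mu)(4|p|^2+\mu)}
\ge\frac{3}{10}R^2\rho([4R^2,\infty)).
\]
Thus $\rho([4R^2,\infty))\le CR^{-2}$ for $R\ge1$, which completes the
proof of (H2).

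\subsection{The Euclidean four-point function}

Fix distinct lattice points $x_1,\dots,x_4$ and let $\varrho=\varrho(x)$.
Let $P_j(y)$ stand for either $S(x_j-y)$ or $G(x_j-y)$. If $i\ne j$,
then at each $y$ one of $P_i$, $P_j$ is at most $C/\varrho$. Hence
$P_iP_j\le C\varrho^{-1/4}(P_i+P_j)^{7/4}$, and \eqref{La} with
$\alpha=14/5$ gives
\[
\|P_iP_j\|_{8/5}\le C\varrho^{-1/4}.
\]
By Young's inequality,
$Y_{ij|kl}\le C\varrho^{-1/2}\|S^2\|_{4/3}\le C\varrho^{-1/2}$. In the
first order term of (c) we replace $S$ by $G$, one factor at a time. By
\eqref{sup}, each replacement costs at most
$C\|P_iP_j\|_{8/5}\|P_l\|_{8/3}\le C\varrho^{-1/4}$. Therefore
\[
\Big|U(x)+6\lambda\int\prod_{j=1}^4G(x_j-y)\,dy\Big|\le C\varrho^{-1/2}.
\]
This bound passes to the limit, where $U$ becomes $S_4^{\tr}$ and
$0\le(4\pi|x|)^{-1}-G(x)\le|x|^{-1/2}$. Replacing $G$ by
$(4\pi|x|)^{-1}$ then changes the integral by at most
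\[
\sum_j\int_{\bbR^3}|x_j-y|^{-1/2}\prod_{i\ne j}|x_i-y|^{-1}dy
\le C\varrho^{-1/2}.
\]
For the last inequality, integrate separately over the balls of radius
$\varrho/2$ about the $x_i$ and over their complement, where the
integrand is at most $\sum_i|x_i-y|^{-7/2}$. This proves (H3), and with
it Proposition~\ref{model}.

\end{document}
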